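\documentclass[a4paper]{article}
\usepackage[leqno]{amsmath}
\usepackage{amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemm}[equation]{Lemma}
\renewcommand{\labelenumi}{(\arabic{enumi})}
\newcommand{\A}{\mathcal{A}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Ext}{\mathrm{Ext}_{\A}}
\newcommand{\Tot}{\mathrm{Tot}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\can}{\mathrm{can}}
\newcommand{\sk}{\mathrm{sk}}

\title{Division by $h_j$ in the Adams spectral sequence for spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section{Introduction}\label{se:intro}

Write $\A$ for the mod $2$ Steenrod algebra and $\Ext^{s,t}$ for $\Ext^{s,t}(\F,\F)$. These groups make up the $E_2$ term of the Adams spectral sequence (ASS) for spheres. A class in $\Ext^{s,t}$ has filtration $s$, internal degree $t$ and stem $t-s$. It \emph{survives} if it is an infinite cycle and not a boundary.

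The fate of the classes $h_i\in\Ext^{1,2^i}$ and of their powers is known. Adams \cite{Adams60} proved that $d_2(h_i)=h_0h_{i-1}^2\ne0$ for $i\ge4$. The Kervaire classes $h_i^2$ survive for $i\le6$, the last case being due to Lin, Wang and Xu \cite{LWX}. Hill, Hopkins and Ravenel \cite{HHR} proved that
\begin{equation}\label{eq:HHR}
h_i^2\text{ supports a non-zero differential for every }i\ge7.
\end{equation}
The classes $h_i^3$ survive only for $i\le4$. The differentials for $i=5,6,7$ were studied by Kan, Wu and W.-H.~Lin respectively (see \cite{Wu,Lin98}), and Burklund and Xu \cite{BX} proved that $d_4(h_i^3)=h_0^3g_{i-2}\ne0$ for all $i\ge6$.

These are cases of Minami's New Doomsday Conjecture \cite{Minami}, which predicts that only finitely many members of a family $a,\ Sq^0a,\ Sq^0Sq^0a,\dots$ of positive filtration survive. Bruner's formula $d_2(Sq^0a)=h_0Sq^1a$, for $a$ of even internal degree, disposes of many families \cite{BMMS}. It says nothing about families in the image of $Sq^1$, such as $h_i^2=Sq^1h_i$. In filtration $3$, the cases left open in \cite{BX} are the families
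\[
Sq^1(h_ih_{i+l})=h_i^2h_{i+l+1}+h_{i+1}h_{i+l}^2,\qquad l\ge2.
\]
Differentials of bounded length cannot settle the conjecture, since Weinan Lin \cite{WLin} has shown that the lengths in \eqref{eq:HHR} tend to infinity.

We prove that every differential of the ASS, whatever its length, forces further differentials one filtration higher and in an explicit range of stems.

\begin{thm}\label{thm:main}
Let $a\in\Ext^{s,s+n}$ be non-zero, let $b\in\Ext^{s-1,s+n}$ be arbitrary, and suppose that $0<n\le2^{j-3}-2$. Then the class
\[
z=ah_j+bh_{j-1}^2
\]
is non-zero and has the following properties.
\begin{enumerate}
\item If $a$ supports a non-zero $d_r$, then $z$ supports a non-zero differential of length at most $r$.
\item If $a$ is not a boundary, then $z$ is not a boundary.
\end{enumerate}
\end{thm}

The Leibniz rule does not give this, because $h_j$ is no longer present at $E_3$. The hypothesis bounds only the ratio of $n$ to $2^j$. For $a\in\Ext^{s,w}$ and $2^j>8w$ it therefore holds along the whole $Sq^0$-family, and if almost all members of the family of $a$ support differentials, so do almost all members of the family of $z$. Starting from \eqref{eq:HHR}, we obtain an analogue of the Kervaire invariant theorem in every filtration. Put
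\[
\vartheta(j_1,\dots,j_k)=Sq^1(h_{j_1}\cdots h_{j_k})=\sum_{i=1}^k h_{j_i}^2\prod_{l\ne i}h_{j_l+1}\ \in\ \Ext^{k+1,\ast}.
\]
These classes are $d_2$-cycles, and $Sq^0$ raises each index by one.

\begin{thm}\label{thm:doom}
Let $k\ge1$, $j_1\ge7$, and $j_{i+1}\ge j_i+3$ for $1\le i<k$. Then $\vartheta(j_1,\dots,j_k)$ supports a non-zero differential, no longer than the one on $h_{j_1}^2$. In particular the New Doomsday Conjecture holds for all these families.
\end{thm}

For $k=2$ this covers the families listed in \cite{BX} except the one with $l=2$. We do not prove the whole conjecture, and we use \eqref{eq:HHR} as an input.

The paper is arranged as follows. In Section~\ref{se:Ext} we construct an operator which divides by $h_j$.

\begin{prop}\label{prop:div}
For $0\le3w<2^j$ there is a homomorphism
\[
\partial_j\colon\Ext^{s+1,2^j+w}\to\Ext^{s,w}
\]
with $\partial_j(ah_j+bh_{j-1}^2)=a$ for all $a\in\Ext^{s,w}$ and $b\in\Ext^{s-1,w}$.
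\end{prop}

Our main work is to show that this operator commutes with Adams differentials. For $E_2$ classes $z$ and $y$, we write $d_rz=y$ if the differentials shorter than $d_r$ vanish on $z$ and $y$ represents $d_r$ of the class of $z$ in $E_r$.

\begin{thm}\label{thm:commute}
Let $z\in\Ext^{s+1,2^j+w}$ with $s,w\ge0$, let $r\ge2$, and suppose that
\begin{equation}\label{eq:range}
2^j\ \ge\ 3w+2s+10r-4.
\end{equation}
If $d_rz=y$, then $d_r(\partial_jz)=\partial_jy$.
\end{thm}

Section~\ref{se:outline} reduces Theorem~\ref{thm:commute} to three statements about cosimplicial spectra, which are proved in Sections~\ref{se:Q} and~\ref{se:props}. We first deduce the two main theorems. We use the vanishing line of Adams \cite{Adams66}:
\begin{equation}\label{eq:vanish}
\Ext^{s,s+n}=0\quad\text{for }0<n<2s-3.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We have $2^j\ge8n+16$, and $s\le(n+3)/2$ by \eqref{eq:vanish}. Put $w=s+n$. Then $3w<2^j$, so $\partial_jz=a$ and $z\ne0$.

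(1) The only class in stem $1$ is the infinite cycle $h_1$, so $n\ge2$. Applying \eqref{eq:vanish} to the target of $d_ra$ gives $s+r\le(n+2)/2$. Hence
\[
3w+2s+10r-4\le3n+10(s+r)-4\le8n+6,
\]
and \eqref{eq:range} holds. If $d_2,\dots,d_r$ all vanished on $z$, then Theorem~\ref{thm:commute} would give $d_ra=0$.

(2) Suppose that $d_rz'=z$ with $z'\in\Ext^{s'+1,2^j+w'}$, where $s'=s-r$ and $w'=w-r+1$. Taking $r$ minimal we have $z'\ne0$, so $s'\ge0$. Now
\[
3w'+2s'+10r-4=3n+5s+5r-1\le3n+10s-1\le8n+14.
\]
Thus $d_r(\partial_jz')=a$ by Theorem~\ref{thm:commute}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:doom}]
We use induction on $k$, the case $k=1$ being \eqref{eq:HHR}. Let $r$ be the length of the differential on $h_{j_1}^2$. Then $r<2^{j_1}$ by \eqref{eq:vanish}. With $j=j_k+1$ we have
\[
\vartheta(j_1,\dots,j_k)=\vartheta(j_1,\dots,j_{k-1})\,h_j+h_{j_1+1}\cdots h_{j_{k-1}+1}\,h_{j-1}^2.
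\]
For $k=2$, Theorem~\ref{thm:main} applies, as $h_{j_1}^2$ has stem $2^{j_1+1}-2\le2^{j-3}-2$. For $k\ge3$, take $s=k$ and $w=\sum_{i<k}2^{j_i+1}<2^j/7$. Since $j_1\le j-7$ and $j\ge3k+5$,
\[
3w+2s+10r<\Bigl(\frac37+\frac18+\frac{10}{128}\Bigr)2^j<2^j.
\]
If $d_2,\dots,d_r$ vanished on $\vartheta(j_1,\dots,j_k)$, then by Theorem~\ref{thm:commute} they would vanish on $\vartheta(j_1,\dots,j_{k-1})$. This contradicts the inductive hypothesis.
\end{proof}

\section{Outline of the proof of Theorem~\ref{thm:commute}}\label{se:outline}

We work in the $\infty$-category of spectra. For a cosimplicial spectrum $X$ put
\[
W^sX=\mathrm{fib}(\Tot X\to\Tot_{s-1}X),\qquad W^s_rX=W^sX/W^{s+r}X.
\]
The spectral sequence of this tower has $E_1^{s,t}=\pi_{t-s}W^s_1X$, the group of normalized cochains in $\pi_tX^s$. For cocycles $z\in E_1^{s,t}$ and $y\in E_1^{s+r,t+r-1}$, the relation $d_rz=y$ means that $z$ lifts to an element of $\pi_{t-s}W^s_rX$ which the boundary map $W^s_rX\to\Sigma W^{s+r}_1X$ sends to $y$.

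A \emph{cosimplicial homotopy} between two maps $X\to Y$ is a map $X\to Y^{\Delta^1}$ restricting to them at the ends. Here $(Y^{\Delta^1})^p$ is the product of copies of $Y^p$ indexed by the monotone maps $[p]\to[1]$. The usual prism formula then gives a chain homotopy $\pi_\ast X^{p+1}\to\pi_\ast Y^p$.

Let $H=H\F$, and put
\[
R^p=H^{\wedge(p+1)},\qquad C^p=\pi_\ast R^p.
\]
Then $C$ is the cobar complex, and the spectral sequence of $R$ is the ASS for spheres. In Section~\ref{se:Ext} we write down a chain homotopy $D\colon C^{p+1}\to C^p[u]$, where $|u|=1$, and define $\partial_j$ to be its coefficient of $u^{2^j}$. The next theorem realizes $D$ by spectra.

\begin{thm}\label{thm:Q}
Fix $\mu\ge0$. There are cosimplicial spectra $\bar R$ and $\cdots\to Q_1\to Q_0=Q$ with the following properties.
\begin{enumerate}
\item There is a map $R\to\bar R$ which makes $\bar C=\pi_\ast\bar R$ the quotient of $C$ by an ideal lying in internal degrees greater than $\mu$.
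\item There is a map $\iota\colon\bigvee_{i\in\Z}\Sigma^{2i}\bar R\to Q$ inducing an isomorphism on $E_2$. There is also a map of cosimplicial groups $\rho\colon\pi_\ast Q\to\bar C[u^{\pm1}]$ such that $\rho\iota_\ast$ is the inclusion of $\bar C[u^{\pm2}]$.
\item There are two maps $\can,\varphi\colon R\to Q$ and a cosimplicial homotopy between them. If $\widetilde D$ is the resulting chain homotopy, then $\rho\widetilde D$ is the reduction of $D$ to $\bar C[u^{\pm1}]$.
\item The restriction of $\can$ to the termwise connective cover $\tau_{\ge t}R$ factors through $Q_{\lfloor t/4\rfloor}$. The restriction of $\varphi$ is null if $t\ge2\mu+2$.
\end{enumerate}
\end{thm}

The two maps come from the canonical map and the Frobenius map into a Tate construction. Comparing them is also the mechanism behind Jones's work on root invariants and the Kahn--Priddy theorem \cite{Jones}. What we need in addition is that both maps vanish in high internal degrees.

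\begin{prop}\label{prop:ghost}
For the tower constructed in Theorem~\ref{thm:Q}, the map $Q^p_{\nu+1}\to Q^p_\nu$ is zero on homotopy groups whenever $\nu\ge\mu+\lfloor p/2\rfloor$.
\end{prop}

A homotopy between two vanishing maps commutes with differentials, in the following sense.

\begin{prop}\label{prop:prism}
Let $f_0,f_1\colon X\to Y$ be joined by a cosimplicial homotopy with chain homotopy $\widetilde D$, and assume that each $\pi_\ast Y^p$ is an $\F$-vector space. Suppose that $f_0$ and $f_1$ both induce zero on $\pi_\ast W^s_r$, where $s\ge1$ and $r\ge2$. If $z$ has filtration $s$ and $d_rz=y$, then $d_r(\widetilde Dz)=\widetilde Dy$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:commute}]
Represent $z$ and $y$ by normalized cocycles. Put $t=2^j+w$, $\mu=w+r-1$ and $X=\tau_{\ge t}R$. Then \eqref{eq:range} reads
\begin{equation}\label{eq:range2}
t\ \ge\ 4\mu+2(s+r)+4r.
\end{equation}
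The spectrum $W^{s+1}_r(\tau_{<t}R)$ has no homotopy in degrees $\ge t-s-1$, and $\pi_\ast X\to C$ is injective. So $d_rz=y$ holds in the spectral sequence of $X$.

We claim that $\can,\varphi\colon X\to Q$ induce zero on $\pi_\ast W^{s+1}_r$. For $\varphi$ this follows from Theorem~\ref{thm:Q}(4). Put $\nu=\mu+\lfloor(s+r)/2\rfloor$. By \eqref{eq:range2} and Theorem~\ref{thm:Q}(4), the map $\can$ factors through
\[
Q_{\nu+r}\to Q_{\nu+r-1}\to\cdots\to Q_\nu.
\]
The functor $W^{s+1}_r$ has a filtration with $r$ layers $W^p_1$, $s+1\le p\le s+r$. Each of the $r$ maps displayed is zero on the homotopy of each layer, by Proposition~\ref{prop:ghost}. Each therefore raises filtration on $\pi_\ast W^{s+1}_r$, and their composite is zero. This proves the claim.

By Proposition~\ref{prop:prism}, $d_r(\widetilde Dz)=\widetilde Dy$ in the spectral sequence of $Q$. By Theorem~\ref{thm:Q}(2), from $E_2$ on this spectral sequence is a direct sum of shifted copies of that of $\bar R$, one for each even power of $u$, and the components of a class can be read off by applying $\rho$. We take the component of $u^{2^j}$. Theorem~\ref{thm:Q}(3) then gives $d_r(\partial_jz)=\partial_jy$ in the spectral sequence of $\bar R$.

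Finally, the fibre of $R\to\bar R$ is termwise $(w+r)$-connective. So the map $\pi_{w-s}W^s_rR\to\pi_{w-s}W^s_r\bar R$ is an isomorphism, and the two $E_1$ terms agree in internal degrees at most $w+r-1$. Hence the same relation holds in the ASS.
\end{proof}

\section{Calculations in the cobar complex}\label{se:Ext}

In this section we define $D$ and prove Proposition~\ref{prop:div}.

Let $x\in H^1(\mathbb{R}P^\infty)$ be the generator. Let $x_i$ be its image in $R^p$-cohomology under the inclusion $H\to R^p$ of the $i$th factor, $0\le i\le p$. By Milnor \cite{Milnor},
\[
C^p=\F[\xi_{n,i}:n\ge1,\ 1\le i\le p],\qquad|\xi_{n,i}|=2^n-1,
\]
where the generators are determined by
\begin{equation}\label{eq:milnor}
x_i=\xi^{(i)}(x_{i-1}),\qquad\xi^{(i)}(x)=\sum_{n\ge0}\xi_{n,i}\,x^{2^n},\qquad\xi_{0,i}=1.
\end{equation}
So a cochain $z\in C^p$ is a polynomial function $z(f_1,\dots,f_p)$ of $p$ additive power series with leading term $x$. The complex $C$ is the standard cochain complex of the group of such series under composition. The inner cofaces replace $f_i,f_{i+1}$ by $f_{i+1}\circ f_i$, and the product $\cup$ is concatenation. The class $h_j$ is represented by $\xi_1^{2^j}$, where $\xi_1=\xi_{1,1}\in C^1$.

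Let $g(x)=x+ux^2$, and write $f^g=g^{-1}\circ f\circ g$. Define $\kappa\colon C^p\to C^p[u]$ and $D\colon C^{p+1}\to C^p[u]$ by
\begin{align}
(\kappa z)(f_1,\dots,f_p)&=z(f_1^g,\dots,f_p^g),\notag\\
(Dz)(f_1,\dots,f_p)&=\sum_{i=0}^pz(f_1^g,\dots,f_i^g,\,g,\,f_{i+1},\dots,f_p).\label{eq:D}
\end{align}
Both preserve internal degree. The operator $D$ is the familiar homotopy showing that inner automorphisms act trivially on group cohomology. It satisfies
\begin{equation}\label{eq:Drules}
dD+Dd=\kappa+\mathrm{id},\qquad D(y\cup z)=Dy\cup z+\kappa y\cup Dz.
\end{equation}
The next estimate is similar in spirit to the one behind Boardman's five halves theorem \cite{Boardman}.

\begin{lemm}\label{lem:degree}
If $z$ has internal degree $t$, then $\kappa z$ has degree at most $3t/4$ in $u$.
\end{lemm}

\begin{proof}
Write $f=\sum a_nx^{2^n}$ and $f^g=\sum b_nx^{2^n}$. The equation $g\circ f^g=f\circ g$ says that
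\[
b_n+ub_{n-1}^2=a_n+u^{2^{n-1}}a_{n-1}.
\]
So $b_1=a_1$, and by induction $b_n$ has degree at most $3\cdot2^{n-2}-1\le\frac34(2^n-1)$ in $u$ for $n\ge2$. The lemma follows because $\kappa$ is a ring homomorphism on each $C^p$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:div}]
For a cochain $z$ of internal degree $t=2^j+w$, let $\partial_jz$ be the coefficient of $u^{2^j}$ in $Dz$. Since $3w<2^j$ we have $3t/4<2^j$, so $u^{2^j}$ does not occur in $\kappa z+z$. By \eqref{eq:Drules}, $\partial_j$ is a chain map.

We have $\kappa(\xi_1^m)=\xi_1^m$ and $D(\xi_1^m)=u^m$, and hence $D(\xi_1^m\cup\xi_1^m)=0$. For cocycles $a,b$ of internal degree $w$ it follows that
\begin{align*}
D(a\cup\xi_1^{2^j})&=Da\cup\xi_1^{2^j}+u^{2^j}\kappa a,\\
D(b\cup\xi_1^{2^{j-1}}\cup\xi_1^{2^{j-1}})&=Db\cup\xi_1^{2^{j-1}}\cup\xi_1^{2^{j-1}}.
\end{align*}
Both $Da$ and $Db$ have degree at most $w<2^j$ in $u$, and $\kappa a$ has constant term $a$. So the coefficients of $u^{2^j}$ are $a$ and $0$ respectively.
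\end{proof}

\section{Proof of Theorem~\ref{thm:Q}}\label{se:Q}

We first filter $R$ and compute the Frobenius map on the associated graded. We then obtain $Q$ from the Tate construction on $R$ by taking two successive quotients. A filtered spectrum is a tower $\cdots\to X_1\to X_0$. Smash products of filtered spectra are Day convolutions, so that the associated graded functor $\gr$ is symmetric monoidal.

Give $\xi_{n,i}$ the \emph{weight} $2^{n-1}$, as in Mahowald's work on Brown--Gitler spectra \cite{Mahowald}. A monomial $m$ of degree $d$ with $k$ factors has $2\,\wt(m)=d+k$. In particular $\wt(m)\le d$.

\begin{lemm}\label{lem:weight}
There is a cosimplicial filtered $E_\infty$ ring $F_\ast R$ with $F_0R=R$, such that $\pi_\ast F_\nu R^p$ maps isomorphically onto the ideal of $C^p$ spanned by the monomials of weight at least $\nu$. The map $\tau_{\ge2\nu}R\to R$ factors through $F_\nu R$.
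\end{lemm}

\begin{proof}
Multiplication gives a map from $R$ to the constant cosimplicial ring $H$. Define
\[
F_\nu R^p=\Tot\bigl([k]\mapsto\tau_{\ge2\nu}(H^{\wedge_{R^p}(k+1)})\bigr).
\]
This is a filtered $E_\infty$ ring, naturally in $[p]$, and it receives a map from $\tau_{\ge2\nu}R^p$. The fibre of $R^p\to H$ is $1$-connective, so $F_0R^p=R^p$.

We have $R^p=R^1\wedge_H\cdots\wedge_HR^1$ and $H\wedge_{R^1}H=\mathrm{THH}(\F)$. By B\"okstedt's theorem, $\pi_\ast\mathrm{THH}(\F)$ is polynomial on a class of degree $2$ (see \cite[\S IV.4]{NS}). Hence
\[
\pi_\ast(H\wedge_{R^p}H)=\F[\sigma_1,\dots,\sigma_p],\qquad|\sigma_i|=2,
\]
and the $\sigma_i$ are primitive for degree reasons. The $E_2$ term of the spectral sequence for $\pi_\ast F_0R^p$ is the cohomology of this Hopf algebra. It is polynomial on the classes $[\sigma_i^{2^{n-1}}]$, of filtration $1$ and stem $2^n-1$. This has the Poincar\'e series of $C^p$, so there are no differentials.

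As $E_\infty$ is generated in filtration $1$, the resulting filtration on $C^p$ is by powers of the augmentation ideal $I$. The spectral sequence for $F_\nu R^p$ is the part of this one in internal degrees at least $2\nu$. So $\pi_dF_\nu R^p$ is the degree $d$ part of $I^{2\nu-d}$, where non-positive powers mean $C^p$. This is the span of the monomials of degree $d$ and weight at least $\nu$.
\end{proof}

Put $\bar R=R/F_{\mu+1}R$. This gives Theorem~\ref{thm:Q}(1).

Next we recall the Tate-valued Frobenius $\varphi\colon E\to E^{tC_2}$ of an $E_\infty$ ring $E$ with trivial $C_2$-action \cite[\S IV.1]{NS}. It is the Tate diagonal $E\to(E\wedge E)^{tC_2}$ followed by multiplication, and it is a natural map of $E_\infty$ rings. So is the canonical map $\can\colon E\to E^{hC_2}\to E^{tC_2}$. For a filtered $E_\infty$ ring, the composites
\[
F_\nu E\to(F_\nu E\wedge F_\nu E)^{tC_2}\to(F_{2\nu}E)^{tC_2}
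\]
form a natural map of filtered $E_\infty$ rings, since the filtered Tate diagonal is lax symmetric monoidal \cite[Appendix A]{AMMN}. We put
\[
T^p_\nu=(F_{2\nu}R^p)^{tC_2}
\]
and obtain a map $\varphi\colon F_\ast R\to T_\ast$ of cosimplicial filtered $E_\infty$ rings.

We have $\pi_\ast H^{tC_2}=\F[u^{\pm1}]$ with $|u|=1$. Let $u_i\in\pi_1T^p_0$ be the image of $u$ under the inclusion of the $i$th factor. Regarding $F_{2\nu}R^p$ as an $H$-module through the $0$th factor, we get
\[
\pi_\ast T^p_\nu=(\pi_\ast F_{2\nu}R^p)((u_0^{-1})).
\]
The map $\can$ is the inclusion of $C^p$ in $C^p((u_0^{-1}))$. We give $u_0$ weight $0$.

The Frobenius of $H$ is the total Steenrod square \cite[Theorem IV.1.15]{NS}, so it sends $x$ to $x+ux^2$. By naturality, $\varphi$ sends $x_i$ to $g_i(x_i)$, where $g_i(x)=x+u_ix^2$. Applying $\varphi$ to \eqref{eq:milnor} gives
\begin{equation}\label{eq:conj}
g_i\circ\xi^{(i)}=(\varphi\xi^{(i)})\circ g_{i-1}.
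\end{equation}
This is a known form of Steinberger's formulas for the Dyer--Lashof operations on the dual Steenrod algebra; see \cite{BMMS,BJ,Wilson}. In coefficients it reads
\begin{equation}\label{eq:coeff}
\xi_{n+1,i}+u_i\,\xi_{n,i}^2=\varphi(\xi_{n+1,i})+u_{i-1}^{2^n}\,\varphi(\xi_{n,i}),\qquad n\ge0.
\end{equation}
For $1\le i\le p$ and $S\subset\{1,\dots,p\}$ put
\[
\delta_i=u_i^2+u_{i-1}^2,\qquad e_S=\prod_{i\in S}\xi_{1,i}.
\]

\begin{lemm}\label{lem:basis}
The group $\pi_\ast(T^p_\nu/T^p_{\nu+1})$ is free over $\F[u_0^{\pm1}]$ on the elements
\[
\delta_1^{k_1}\cdots\delta_p^{k_p}\,\varphi(m)\,e_S,\qquad k_1+\dots+k_p+\wt(m)+\lfloor|S|/2\rfloor=\nu,
\]
where $m$ runs over the monomials of $C^p$.
\end{lemm}

\begin{proof}
Since $\varphi$ is filtered, $\varphi(\xi_{n,i})$ has weight at least $2^n$. The case $n=0$ of \eqref{eq:coeff} is
\begin{equation}\label{eq:xi1}
u_i+u_{i-1}=\xi_{1,i}+\varphi(\xi_{1,i}).
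\end{equation}
So the terms of lowest weight in $u_i$ and $\delta_i$ are $u_0$ and $\xi_{1,i}^2$. For $n\ge1$, \eqref{eq:coeff} shows that the term of lowest weight in $\varphi(\xi_{n,i})$ is
\[
u_0^{-2^n}(\xi_{n+1,i}+u_0\,\xi_{n,i}^2),
\]
of weight $2^n$. These terms, together with the $\xi_{1,i}$, are polynomial generators of the associated graded ring $C^p[u_0^{\pm1}]$ over $\F[u_0^{\pm1}]$. Hence the leading terms of the listed elements form a basis in weights $2\nu$ and $2\nu+1$.
\end{proof}

Our first quotient kills $\varphi(F_{\mu+1}R)$. Let $\bar F_\ast$ be the filtered $F_\ast R$-algebra with $\bar F_\nu=F_\nu R/F_{\mu+1}R$ for $\nu\le\mu$ and $\bar F_\nu=0$ otherwise. Form $T_\ast\wedge_{F_\ast R}\bar F_\ast$ using $\varphi$, and let $U_\ast$ be its completion with respect to the filtration. This is a cosimplicial filtered $E_\infty$ ring, and $\varphi\colon R\to U_0$ factors through $\bar F_0=\bar R$.

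Let $L=\F[u_0^{\pm1}][[\delta_1,\dots,\delta_p]]$, completed in each degree, and let $\m=(\delta_1,\dots,\delta_p)$. We put $\m^k=L$ for $k\le0$.

\begin{lemm}\label{lem:U}
The group $\pi_\ast U^p_0$ is a free $L$-module on the finitely many elements $\varphi(m)e_S$ with $\wt(m)\le\mu$. The group $\pi_\ast U^p_\nu$ maps isomorphically onto its submodule
\[
\bigoplus_{m,S}\ \m^{\,\nu-\wt(m)-\lfloor|S|/2\rfloor}\,\varphi(m)e_S.
\]
\end{lemm}

\begin{proof}
We have $\gr\,U=\gr\,T\wedge_{\gr F_\ast R}\gr\,\bar F$. By Lemma~\ref{lem:basis}, $\pi_\ast\gr\,T^p$ is free over $\pi_\ast\gr\,F_\ast R^p$. So $\pi_\ast\gr\,U^p$ has as a basis those elements of Lemma~\ref{lem:basis} with $\wt(m)\le\mu$. They lift to $\pi_\ast U^p_\nu$, because they lift to $\pi_\ast T^p_\nu$. Thus the long exact sequences of the filtration break up into short exact sequences, and the lemma follows from $U_\nu=\lim_{\nu'}U_\nu/U_{\nu'}$.
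\end{proof}

Our second quotient kills the $\delta_i$. To form it cosimplicially we use the $E_2$ ring
\[
B=\Sigma^\infty_+\Omega S^3=\Sigma^\infty_+\Omega^2\mathbb{H}P^\infty.
\]
Let $\beta\in\pi_2B$ be the class of the bottom cell of $\Omega S^3$. Put $Z=H\Z^{tC_2}$, so that $\pi_\ast Z=\F[u^{\pm2}]\subset\pi_\ast H^{tC_2}$. The element $u^2$ gives a map from $S^4$ to the double delooping of $GL_1Z$. The obstructions to extending it over $\mathbb{H}P^\infty$ lie in odd homotopy groups of $Z$, and so vanish. Looping twice, we get an $E_2$ map $B\to Z$ sending $\beta$ to $u^2$. (For this use of evenness compare \cite{CM}.)

As $B$ is an algebra in $E_1$ rings, we now have maps of cosimplicial $E_1$ rings
\begin{equation}\label{eq:B}
B\longleftarrow B^{\wedge(p+1)}\longrightarrow Z^{\wedge(p+1)}\longrightarrow(H\Z^{\wedge(p+1)})^{tC_2}\longrightarrow T^p_0.
\end{equation}
The left one is multiplication. The composite to the right sends the class $\beta_i$ of the $i$th factor to $u_i^2$. Define
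\[
Q^p_\nu=U^p_\nu\wedge_{B^{\wedge(p+1)}}B.
\]

\begin{lemm}\label{lem:koszul}
For a $T^p_0$-module $N$ there is a natural spectral sequence with finitely many columns converging to $\pi_\ast(N\wedge_{B^{\wedge(p+1)}}B)$. Its $E^4$ term is the Koszul homology $H_\ast(\delta_1,\dots,\delta_p;\pi_\ast N)$. If the action of $B^{\wedge(p+1)}$ on $N$ factors through $B$, then all its differentials vanish.
\end{lemm}

\begin{proof}
A $B^{\wedge(p+1)}$-module is a local system of spectra on $(S^3)^{p+1}$, and the multiplication of $B$ is induced by the group multiplication $(S^3)^{p+1}\to S^3$. So $N\wedge_{B^{\wedge(p+1)}}B$ is the homotopy colimit of $N$ over the fibre $K$ of this map. We identify $(S^3)^p$ with $K$ by
\[
(k_1,\dots,k_p)\mapsto(k_1,\ k_1^{-1}k_2,\ \dots,\ k_p^{-1}).
\]
The Atiyah--Hirzebruch spectral sequence of this colimit has $E^2=E^3=H_\ast(K;\F)\otimes\pi_\ast N$. Its $d^3$ is the cap product with the class in $H^3(K;\pi_2B^{\wedge(p+1)})$ whose value on the $i$th sphere is $\beta_{i-1}-\beta_i$. That element acts as $\delta_i$, so $d^3$ is the Koszul differential. If the action factors through $B$, then the local system is constant on $K$. The spectral sequence then degenerates, since $K$ is stably a wedge of spheres.
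\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Q}]
Part (1) was noted above. Let $\can,\varphi\colon R\to Q$ be the maps $R\to T_0$ of the same names, followed by $T_0\to U_0\to Q$. Part (4) follows from Lemma~\ref{lem:weight}, since $\can$ maps $F_{2\nu}R$ to $T_\nu$ and $\varphi$ factors through a map $\bar\varphi\colon\bar R\to Q$.

(2) By Lemmas~\ref{lem:U} and~\ref{lem:koszul}, $\pi_\ast Q^p$ is the quotient ring $\pi_\ast U^p_0/\m$. It is free over $\F[u_0^{\pm1}]$ of rank $2^p\dim\bar C^p$. Let
\[
V^p=\F[u_0^{\pm1},\dots,u_p^{\pm1}]/(\delta_1,\dots,\delta_p).
\]
The map $\bar\varphi$ and the elements $u_i$ give a map of cosimplicial rings $\bar C\otimes V\to\pi_\ast Q$. It is onto by \eqref{eq:xi1}, and so is an isomorphism by a count of ranks.

Now $V$ is the Amitsur complex of the faithfully flat extension $\F[u^{\pm2}]\subset\F[u^{\pm1}]$. Its cohomology is $\F[u^{\pm2}]$, in cosimplicial degree zero. By the Eilenberg--Zilber theorem, $\bar C[u^{\pm2}]\to\pi_\ast Q$ is an isomorphism on cohomology.

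The cosimplicial spectrum $Q$ is a right $B$-module. The element $\beta$ acts on its homotopy as $u_0^2$, and hence acts by an equivalence. Let $\iota$ be $\beta^i\bar\varphi$ on the $i$th summand, and let $\rho\colon\bar C\otimes V\to\bar C[u^{\pm1}]$ send each $u_i$ to $u$. These have the required properties.

(3) A map of cosimplicial $E_\infty$ rings $R\to Y$ is the same thing as an $E_\infty$ map $H\to Y^0$. Taking $Y=T_0^{\Delta^1}$, we see that the pair $\can,\varphi\colon H\to H^{tC_2}$ determines a cosimplicial homotopy between $\can$ and $\varphi$. Its chain homotopy is the sum over $0\le i\le p$ of the maps induced by certain ring maps $R^{p+1}\to T^p_0$. The $i$th of these applies $\can$ to the first $i+1$ factors, placing them in positions $0,\dots,i$. It applies $\varphi$ to the others, placing them in positions $i,\dots,p$. So it sends the classes $x_0,\dots,x_{p+1}$ to
\[
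x_0,\ \dots,\ x_i,\ g_i(x_i),\ \dots,\ g_p(x_p),
\]
and it sends the $p+1$ series of \eqref{eq:milnor} to
\[
\xi^{(1)},\ \dots,\ \xi^{(i)},\ g_i,\ \varphi\xi^{(i+1)},\ \dots,\ \varphi\xi^{(p)}.
\]
We pass to $\pi_\ast Q^p$ and apply the ring homomorphism $\rho$. Then each $g_k$ becomes $g$, and $\varphi\xi^{(k)}$ becomes the $k$th universal series $f_k$ over $\bar C^p$. By \eqref{eq:conj}, $\xi^{(k)}$ becomes $f_k^g$. We obtain exactly the $i$th term of \eqref{eq:D}.
\end{proof}

\section{Proofs of Proposition~\ref{prop:ghost} and Proposition~\ref{prop:prism}}\label{se:props}

\begin{proof}[Proof of Proposition~\ref{prop:ghost}]
Put $N=U^p_\nu/U^p_{\nu+1}$. By the long exact sequence it suffices to show that
\begin{equation}\label{eq:inj}
Q^p_\nu=U^p_\nu\wedge_{B^{\wedge(p+1)}}B\ \longrightarrow\ N\wedge_{B^{\wedge(p+1)}}B
\end{equation}
is injective on homotopy groups. We compare the spectral sequences of Lemma~\ref{lem:koszul} for the two sides.

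First we show that the one on the right degenerates. The ring $T^p_0$ acts on $N$ through $\gr_0T^p=(R^p/F_2R^p)^{tC_2}$. The homotopy of $R^p/F_2R^p$ is spanned by $1$ and the $\xi_{1,i}$, so it lies in degrees $0$ and $1$. Since $\pi_1H\Z^{\wedge(p+1)}=0$, multiplication identifies $\tau_{\le1}H\Z^{\wedge(p+1)}$ with $H\Z$. So the $E_\infty$ map $H\Z^{\wedge(p+1)}\to R^p/F_2R^p$ factors through the multiplication of $H\Z$. By \eqref{eq:B}, the action of $B^{\wedge(p+1)}$ on $N$ therefore factors through
\[
B^{\wedge(p+1)}\to Z^{\wedge(p+1)}\to Z.
\]
This composite factors through the multiplication of $B$, because $B\to Z$ is an $E_2$ map. The last part of Lemma~\ref{lem:koszul} now applies.

Next we show that the map of $E^4$ terms is injective. As $\nu\ge\mu+\lfloor p/2\rfloor$, all the exponents in Lemma~\ref{lem:U} are non-negative. So the map is a sum of maps
\[
H_\ast(\delta_1,\dots,\delta_p;\m^k)\to H_\ast(\delta_1,\dots,\delta_p;\m^k/\m^{k+1}),\qquad k\ge0.
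\]
The Koszul complex on the right has zero differential. Hence a class in the kernel is represented by a cycle with coefficients in $\m^{k+1}$. The Koszul complex of $L$ resolves $L/\m$, and its differential raises the degree of the coefficients in the $\delta_i$ by exactly one. So such a cycle bounds a chain with coefficients in $\m^k$, and the kernel is zero.

It follows that the spectral sequence on the left degenerates at $E^4$, and that \eqref{eq:inj} is injective on $E^\infty$. As the filtrations are finite, it is injective on homotopy groups.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:prism}]
The spectrum $\Tot_qY$ is the spectrum of cosimplicial maps from $\sk_q\Delta^\bullet$ to $Y$. Likewise $\Tot_q(Y^{\Delta^1})$ is the spectrum of maps from $\sk_q(\Delta^\bullet\times\Delta^1)$ to $Y$. We have inclusions
\[
(\sk_{q-1}\Delta^\bullet)\times\Delta^1\subset\sk_q(\Delta^\bullet\times\Delta^1).
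\]
So the cosimplicial homotopy gives null-homotopies, compatible as $q$ varies, of the composites
\[
W^qX\xrightarrow{\ f_0-f_1\ }W^qY\longrightarrow W^{q-1}Y.
\]
Thus $f_0-f_1$ lifts to a map of towers $W^qX\to G^q$, where
\[
G^q=\mathrm{fib}(W^qY\to W^{q-1}Y)=\Sigma^{-1}W^{q-1}_1Y.
\]
The structure maps $G^{q+1}\to G^q$ are canonically null, as they factor through the fibre of the identity of $W^qY$. So the tower $G$ is the sum of its terms, and the lift consists of maps $W^q_1X\to G^q$. The standard triangulation of the prism $\Delta^{q-1}\times\Delta^1$ identifies their effect on homotopy groups with $\widetilde D$.

Passing to quotients, we find that $f_0-f_1$ factors as
\[
W^s_rX\longrightarrow G^s\vee\Sigma G^{s+r}=\Sigma^{-1}W^{s-1}_1Y\vee W^{s+r-1}_1Y\xrightarrow{\ \gamma\ }W^s_rY.
\]
Here $\gamma$ is the boundary map on the first summand and the inclusion on the second. Choose $\tilde z\in\pi_\ast W^s_rX$ lifting $z$ and with boundary $y$. The first map sends it to $(\widetilde Dz,\widetilde Dy)$. By hypothesis $(f_0-f_1)\tilde z=0$, so $\gamma$ kills this pair.

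By the octahedral axiom the fibre of $\gamma$ is $\Sigma^{-1}W^{s-1}_rY$. It maps to the two summands by the projection and the boundary map, up to a sign which has no effect mod $2$. Hence some element of $\pi_\ast W^{s-1}_rY$ lifts $\widetilde Dz$ and has boundary $\widetilde Dy$. This says that $d_r(\widetilde Dz)=\widetilde Dy$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Adams60} J.~F. Adams, On the non-existence of elements of Hopf invariant one, \emph{Ann. of Math.} 72 (1960).

\bibitem{Adams66} J.~F. Adams, A periodicity theorem in homological algebra, \emph{Proc. Cambridge Philos. Soc.} 62 (1966).

\bibitem{AMMN} B.~Antieau, A.~Mathew, M.~Morrow and T.~Nikolaus, On the Beilinson fiber square, \emph{Duke Math. J.} 171 (2022).

\bibitem{BJ} T.~Bisson and A.~Joyal, $Q$-rings and the homology of the symmetric groups, \emph{Contemp. Math.} 202 (1997).

\bibitem{Boardman} J.~M. Boardman, On manifolds with involution, \emph{Bull. Amer. Math. Soc.} 73 (1967).

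\bibitem{BMMS} R.~R. Bruner, J.~P. May, J.~E. McClure and M.~Steinberger, \emph{$H_\infty$ ring spectra and their applications}, Lecture Notes in Math. 1176, Springer, 1986.

\bibitem{BX} R.~Burklund and Z.~Xu, The Adams differentials on the classes $h_j^3$, arXiv:2302.11869.

\bibitem{CM} S.~G. Chadwick and M.~A. Mandell, $E_n$ genera, \emph{Geom. Topol.} 19 (2015).

\bibitem{HHR} M.~A. Hill, M.~J. Hopkins and D.~C. Ravenel, On the nonexistence of elements of Kervaire invariant one, \emph{Ann. of Math.} 184 (2016).

\bibitem{Jones} J.~D.~S. Jones, Root invariants and cup-$r$-products in stable homotopy theory, \emph{Bull. London Math. Soc.} 17 (1985).

\bibitem{WLin} Weinan Lin, The length of Kervaire differentials in the Adams spectral sequence, arXiv:2612.33289.

\bibitem{LWX} Weinan Lin, G.~Wang and Z.~Xu, On the last Kervaire invariant problem, arXiv:2412.10879.

\bibitem{Lin98} W.-H. Lin, A differential in the Adams spectral sequence for spheres, \emph{Fields Inst. Commun.} 19 (1998).

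\bibitem{Mahowald} M.~Mahowald, A new infinite family in ${}_2\pi_\ast^s$, \emph{Topology} 16 (1977).

\bibitem{Milnor} J.~Milnor, The Steenrod algebra and its dual, \emph{Ann. of Math.} 67 (1958).

\bibitem{Minami} N.~Minami, The Adams spectral sequence and the triple transfer, \emph{Amer. J. Math.} 117 (1995).

\bibitem{NS} T.~Nikolaus and P.~Scholze, On topological cyclic homology, \emph{Acta Math.} 221 (2018).

\bibitem{Wilson} D.~Wilson, Mod 2 power operations revisited, arXiv:1905.00054.

\bibitem{Wu} P.~Wu, \emph{The differential $d_4(h_6^3)$ in the Adams spectral sequence for spheres}, dissertation, National Tsing-Hua University, 2011; arXiv, July 2013.

\end{thebibliography}
\end{document}
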